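# Classification of Monotone Traveling Wave Solutions to the Balanced Allen–Cahn Equation in $\mathbb R^3$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine all traveling wave solutions of the balanced Allen–Cahn equation in $\mathbb R^3$ that are monotone in the direction of propagation. Apart from the axially symmetric wave, each solution consists of two layers which follow a tilted two-dimensional wave and are joined along zero, one or two edges. The tilted wave and the positions of the edges can be prescribed arbitrarily, and they determine the solution.

## 1. Introduction

When the two wells of $F$ have equal depth, a flat interface of the equation $v_t=\Delta v-F'(v)$ does not move, so a traveling front must be curved. This paper finds all the shapes that a monotone front can take in three dimensions. We assume that $F$ is smooth and
$$F(\pm1)=F'(\pm1)=0,\qquad F''(\pm1)>0,\qquad F>0\ \text{ on }(-1,1).$$
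The model case is $F=\frac14(1-u^2)^2$. Fix $c>0$. A *wave* is a function $u(X,y)$, $X\in\mathbb R^{n-1}$, with
$$\Delta u+cu_y=F'(u),\qquad |u|<1,\qquad u_y>0,\qquad \lim_{y\to\pm\infty}u(X,y)=\pm1. \tag{1.1}$$

**Theorem A** (Chen, Guo, Hamel, Ninomiya, Roquejoffre [CGHNR]). *For every $n\ge2$ and $c>0$ there is a wave which is radial and decreasing in $X$.*

Gui [G] proved that all waves in $\mathbb R^2$ are even after a translation. He asked whether they are unique, and whether every wave in higher dimensions is axially symmetric or a trivial extension of such a wave. A positive answer was thought possible for $n=3$, but Taniguchi [T] constructed counterexamples with two planes of symmetry. The strongest result so far is contained in a recent preprint of Chen and Gui, on which we rely.

**Theorem B** (Chen, Gui [CG]). *Waves in $\mathbb R^2$, and axially symmetric waves in any dimension, are unique up to translation. In $\mathbb R^3$, a solution with $|u|<1$ and $u_y\geq 0$ which tends to $1$ along one vertical line is a wave. Every wave in $\mathbb R^3$ has a vertical plane of symmetry and decreases strictly away from it.*

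This leaves open which waves exist in $\mathbb R^3$. To state the answer, write $X=(x,z)$. Let $U^{c'}$ be the wave of speed $c'$ in $\mathbb R^2$ which is even in $x$ and vanishes at the origin. The *planar waves* are
$$W_b(x,z,y)=U^{c/\sqrt{1+b^2}}\Big(x,\frac{y+bz}{\sqrt{1+b^2}}\Big),\qquad b\in\mathbb R,$$
and their translates. The wave $W_b$ is invariant under the translations $v^\sigma(x,z,y)=v(x,z-\sigma,y+b\sigma)$ along its ridge. We call a function *negligible* if it is $O((y+bz)^{-N})$ for every $N$ as $y+bz\to\infty$, uniformly in $x,z$.

**Theorem 1.1.** *Let $n=3$. For every $b\in\mathbb R$ there is a wave $R_b$, even in $x$, which decreases from $W_b$ to $-1$ in the direction $(0,1,-b)$. Put $\check R_b(x,z,y)=R_{-b}(x,-z,y)$ and $R_b^{+\infty}=\check R_b^{-\infty}=W_b$. Then the following hold.*

*(i) For all $\sigma_-\in[-\infty,\infty)$ and $\sigma_+\in(-\infty,\infty]$ there is exactly one wave $u_{b,\sigma_-,\sigma_+}$ whose difference from $\min\{\check R_b^{\sigma_-},R_b^{\sigma_+}\}$ is negligible.*

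*(ii) Every wave which is not axially symmetric equals some $u_{b,\sigma_-,\sigma_+}$ after a rotation about the vertical axis and a translation.*

**Corollary 1.2.** *Up to translations and orthogonal transformations of $X$, the following list contains every wave in $\mathbb R^3$ exactly once:*

1. *the axially symmetric wave;*
2. *the planar waves $W_b$, $b\ge0$;*
3. *the waves with one edge $R_b$, $b\in\mathbb R$;*
4. *the waves with two edges $D_{b,\lambda}=u_{b,-\lambda,\lambda}$, $b\ge0$, $\lambda\in\mathbb R$.*

*The level sets of $D_{b,\lambda}$ have bounded horizontal sections. Among the waves in 3 and 4, only the $D_{0,\lambda}$ have a second vertical plane of symmetry.*

In particular, Taniguchi's asymmetric fronts belong to the one-parameter family $D_{0,\lambda}$. To our knowledge the waves $R_b$, and $D_{b,\lambda}$ with $b\neq0$, are new.

The corresponding problem for mean curvature flow was solved by Hoffman, Ilmanen, Martín and White [HIMW], building on Spruck and Xiao [SX]. Apart from vertical planes, the complete translating graphs in $\mathbb R^3$ are the bowl, the tilted grim reapers and a one-parameter family of $\Delta$-wings. Our list is longer because the two layers attract each other. Their distance grows like $\log y$ and is not a parameter. The edges move slowly, somewhat like the rim of an ancient pancake [BLT], and each carries a parameter of its own.

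Several of our tools are adapted from earlier work. The Toda equation for interacting layers appears in [CGHNR, dPKW, WW]. Our treatment of it is related to the Liouville theorem of Merle and Zaag [MZ] and uses a quotient from Friedman and McLeod [FrM]. We also use barriers of Fife–McLeod type [FM], the sliding method [BN], and an improvement of flatness in the spirit of Savin [S].

Section 2 contains a comparison principle and integral estimates. Section 3 shows that a wave which is not axially symmetric follows a planar wave away from its edges. Section 4 constructs $R_b$. Section 5 shows that every edge is a translate of the edge of $R_b$, and Section 6 completes the proof.

## 2. Preliminaries

### 2.1. Notation and known facts

Let $\mu=\sqrt{F''(1)}$, $G(s)=\int_{-1}^s\sqrt{2F}$ and $\mathbf e=G(1)$. Let $g'=\sqrt{2F(g)}$, $g(0)=0$. A *profile* is one of the functions $\pm1$ and $g(\mathbf n\cdot X-t)$ with $|\mathbf n|=1$.

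Extend $F$ to $\mathbb R$ and fix $\delta_0$ so that $F''\ge\mu_0>0$ on $\{|s|\ge1-2\delta_0\}$. The *layer* of a function $V$ is $\{|V|\le1-\delta_0\}$.

We quote the following from [CG, Lemmas 2.1 and 2.3]. Every wave satisfies
$$|\nabla u|^2\le2F(u),\qquad \int_{D\times\mathbb R}u_y^2\le C|\partial D| \tag{2.1}$$
for bounded Lipschitz domains $D\subset\mathbb R^2$. If $u(P_j)$ stays in a compact subset of $(-1,1)$ and $u_y(P_j)\to0$, then $u(P_j+\cdot)$ subconverges to a nonconstant profile. In particular $|\nabla u|$ is bounded below on each set $\{|u|\le1-\delta\}$.

A wave which is not axially symmetric will be called a *two-layer wave*. In suitable coordinates it is even in $x$, with $u_x<0$ for $x>0$, and for $s\in(-1,1)$, $\varepsilon>0$ and large $y$,
$$u\ge s\quad\text{if }|z|\le y^{1-\varepsilon}\text{ and }|x|\le\tfrac{1-\varepsilon}{2\mu}\log y, \tag{2.2}$$
$$u\le s\quad\text{if }z=0,\ |x|\ge y^\varepsilon,\quad\text{or if }|z|\le\sqrt y,\ |x|\ge\varepsilon\sqrt y. \tag{2.3}$$
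All but the last bound come from [CG, Theorem 1.1 and Corollary 1.4], where the plane $x=0$ is the one constructed in the proof of their Theorem 1.1. The last bound follows from [CG, Proposition 3.1] and the clearing-out lemma of [I]. Indeed, by (2.2) and evenness, the only possible blow-down in that proposition is the plane $x=0$ with multiplicity two and empty positive phase.

We write $u_0=u(0,z,y)$. The *shadow* of $u$ is $S(u)=\{(z,y):u_0\ge-1+\delta_0\}$.

**Sheared coordinates.** Once a slope $b$ is fixed, we rename $y+bz$ as $y$. The equation becomes $\mathcal Lu=F'(u)$, where
$$\mathcal L=\partial_x^2+(\partial_z+b\partial_y)^2+\partial_y^2+c\partial_y .$$
Then $W_b$ is independent of $z$, and $v^\sigma=v(x,z-\sigma,y)$. Constants may depend on $b$.

**The maximum principle off the layer.** Suppose $f\le m$ in $B_r(P)$, $f\le m'$ on the layer, and $\mathcal Lf\ge\mu_0f-\varrho$ at the other points where $f>0$. Here $m,m',\varrho\ge0$. Comparison with exponentials gives, for some $k>0$,
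$$f(P)\le m'+\varrho/\mu_0+Cme^{-kr}. \tag{2.4}$$
This applies to differences of solutions and to solutions of the linearized equation. Thus an inequality on the layer extends off the layer with a small error.

**The linearized equation at a profile.** Use unsheared coordinates $(\xi,s,y)$ with $\xi=\mathbf n\cdot X$. Bounded entire solutions of $\mathcal Lf=F''(g(\xi))f$ are multiples of $g'$, as one sees by projecting on $g'$ and using the spectral gap. Positive entire solutions are superpositions of functions
$$e^{\alpha s+\beta y}\omega(\xi),\qquad \alpha^2+\beta^2+c\beta\le0. \tag{2.5}$$
This follows from Choquet's theorem, since by the Harnack inequality an extreme solution is proportional to its translates in $s$ and $y$. If equality holds in (2.5), then $\omega$ is a multiple of $g'$. Otherwise $\omega$ grows exponentially at one end, at a rate bounded below.

### 2.2. A comparison principle

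Call $V$ *flat* if on every ball of radius $1/\delta_1$ it is within $\delta_1$ of a profile. If $V$ depends on time, we require this on time intervals of length $1/\delta_1$. The next lemma needs no boundary condition at the bottom of the domain.

**Lemma 2.1.***There are $\beta,\delta_1,C>0$ with the following property. Let $u$ be a solution with $|u|\le1$ in $\Omega\subset\{Y_0<y<Y_1\}$, and let $T_*=C(1+Y_1-Y_0)$. Let $V(t)$, $0\le t\le T_*$, be a flat subsolution of $V_t=\mathcal LV-F'(V)$ with $V\le u$ on $\partial\Omega\cap\{y>Y_0\}$. Then*
$$V(T_*)\le u+Ce^{-\beta(y-Y_0)}\quad\text{in }\Omega.$$
*The analogous statement holds for supersolutions. Likewise, for flat $V$, a subsolution $f\le1$ of $f_t=\mathcal Lf-F''(V)f$ which is nonpositive on that part of the boundary satisfies $f(T_*)\le Ce^{-\beta(y-Y_0)}$.*

*Proof.* Extend $d=(V-u)_+$ by zero to $\{y>Y_0\}$. It suffices to find $T,C$ such that $d(t)\le Me^{-\beta y}$ and $Me^{-\beta Y_0}\ge C$ imply $d(t+T)\le\frac12Me^{-\beta y}$. Since $d\le3$, only points far above the bottom matter.

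By compactness we may assume that $V=g(\xi)$, or one of its limits $\pm1$, in all of $\mathbb R^3$. We must show that $d(0)\le e^{-\beta y}$ implies $d(t)\le Ce^{-\beta(y+ct/2)}$. This is needed both when $g-d$ is a supersolution and when $d$ is a subsolution of the linearized equation.

Let $p$ be the affine function which equals $y$ on $\{\xi=0\}$ and is constant along the normals. In the linear case, $e^{-\beta ct/2}(e^{-\beta p}g'+\delta e^{-\beta y})$ is a supersolution for small $\beta,\delta$, and this gives the claim.

In the nonlinear case take $\varepsilon,\varepsilon_1,\beta$ small and $C_1$ large, and put
$$\underline v=g\big(\xi-s(p+\tfrac{ct}2-C_1)\big)-\vartheta(y+\tfrac{ct}2-C_1),$$
$$s(p)=\tfrac\varepsilon\beta\log(1+e^{-\beta p}),\qquad \vartheta(y)=\frac{\varepsilon_1\varepsilon}{1+e^{\beta y}}.$$
Since $|g''|\le Cg'$, the first term of $\underline v$ is a subsolution with margin $g'|s'|(c/2-C\beta-C\varepsilon)$. This absorbs the error caused by $\vartheta$ on the layer, so $\underline v$ is a subsolution.

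We compare $\underline v$ with $g-d$ in $\{y\ge C_2-3ct/4\}$, where $1\ll C_2\ll C_1$. They are ordered at $t=0$. On the moving boundary, $\underline v\le-1$ unless $\xi\ge\varepsilon't+C$, for some $\varepsilon'>0$. At the remaining points $g-d\ge1-\varepsilon_1\varepsilon/2$. The reason is that a balanced equation has spreading speed zero [AW]: in the frame without drift, a large ball of the positive phase of radius $\varepsilon't+C$ keeps its center for time $t$. Thus $g-d\ge\underline v$, which proves the claim. ∎

**Corollary 2.2.** *Let $\Omega$ lie at heights of order $Y$. Let $V$ be flat and nondecreasing in $y$, with $|\mathcal LV-F'(V)|\le\nu$, and $V_y\ge Y^{-2}$ on its layer. If $u\ge V-\nu$ on $\partial\Omega\cap\{y>Y_0\}$, then*
$$u\ge V(x,z,y-CY^3\nu)-C\nu-Ce^{-\beta(y-Y_0)}\quad\text{in }\Omega.$$
*The same holds for upper bounds.*

*Proof.* Apply Lemma 2.1 to $V(x,z,y-CtY^2\nu)-C\nu$. ∎

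When the corollary is iterated over dyadic ranges of heights, the shifts add up. Hence negligible errors on the boundary produce negligible errors inside.

### 2.3. Integral estimates

Let $Q_r=\{|z-z_0|<r,\ |y-y_0|<r^2\}$. These boxes are comparable in sheared and unsheared coordinates, and here we use the latter. Put $\nabla'=(\partial_z,\partial_y)$.

Let $u$ be a two-layer wave with $u\le-1+\delta_0$ for $|x|\ge w$ over $Q_{4r}$, where $C\log r\le w\le r$. With all $x$-integrals taken over $(0,2w)$, set
$$H=\frac1{\mathbf e}\int G(u),\qquad \mathcal X=\frac12\int\big[(\sqrt{2F(u)}+u_x)^2+|\nabla'u|^2\big],$$
$$\mathcal K=\int u_y^2,\qquad f=F(u_0)+\frac12|\nabla'u_0|^2 .$$
Boundary terms at $x=2w$ are $O(r^{-10})$ by (2.4), and we omit them.

**Lemma 2.3.** *(a) The means of $\mathcal X$ and $f$ over $Q_{2r}$ are at most $Cw^2/r^2$ and $Cw/r^2$, respectively.*

*(b) Suppose $Q_{4r}\subset S(u)$. Then $\iint_{Q_r}\mathcal K\le Cw^2/r$, and the same bound holds for $\iint\mathcal X$ over any horizontal strip of height one in $Q_r$. If $P,P'\in Q_{r/2}$ lie in a common box of size $r'\ge1$, then*
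$$|H(P)-H(P')|\le Cw\big(\sqrt{r'/r}+w/r\big). \tag{2.6}$$
*If $\epsilon=w^2/r$ is small, then over $Q_{r/2}$ we have $u=g(l-|x|)+O(\epsilon^{1/5})$ and $H=l+\mathrm{const}+O(w\epsilon^{1/5})$. Here $l(z,y)$ is the positive zero of $u$.*

*Proof.* Let $E=\frac12|\nabla u|^2+F(u)$, so that $\partial_j(E\delta_{ij}-u_iu_j)=cu_yu_i$. Let $m=(m_1,m_2)=-\int u_x\nabla'u$. We integrate the $x$-component with weights $1$ and $x$, and the $y$-component with weight $1$. This gives
$$\operatorname{div}'m+cm_2=f, \tag{2.7}$$
$$\mathcal X\le\int(E-u_x^2)=-\operatorname{div}'\!\int xu_x\nabla'u-c\int xu_xu_y, \tag{2.8}$$
$$\partial_y\big(\mathcal X-\mathcal K+G(u_0)\big)-\partial_z\int u_yu_z=c\mathcal K. \tag{2.9}$$
The inequality in (2.8) follows from (2.1). So do the bounds $\int u_x^2\le\mathbf e$, $|m|\le C\sqrt{\mathcal X}$ and $0\le m_2\le\mathbf eH_y$. Also $\iint H_y\le Cwr$.

Testing (2.8) with the square of a cutoff gives the bound on $\mathcal X$. Testing (2.7) then gives the bound on $f$.

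In the shadow, $0\le\mathbf e-G(u_0)\le Cf$, and $G(u_0)$ is monotone in $y$. Multiplying (2.9) by $\eta(z)^2$ gives
$$\frac d{dy}\int\eta^2\big(\mathcal X-\mathcal K+G(u_0)-\mathbf e\big)dz\ge\frac c2\int\eta^2\mathcal K\,dz-C\int\eta'^2\mathcal X\,dz.$$
We integrate between two heights chosen by (a) to bound $\iint\mathcal K$. We then integrate from a unit strip to bound $\iint\mathcal X$ there.

Since $|H_z|\le C(\sqrt{\mathcal X}+\mathcal X)$ and $0\le H_y\le C\sqrt{\mathcal K(1+\mathcal X)}$, the estimate (2.6) holds for averages. By monotonicity in $y$ it holds pointwise. Finally, the uniform $C^2$ bounds give $u_x=-\sqrt{2F(u)}+O(\epsilon^{1/5})$. This ordinary differential equation is stable in both directions away from $x=l$, which proves the last assertion. ∎

We also have $\mathbf e\nabla'H=m+\mathbf r$, where $\mathbf r=\int(\sqrt{2F(u)}+u_x)\nabla'u$. Hence
$$\mathbf e(\Delta'H+cH_y)=f+\operatorname{div}'\mathbf r+c\,\mathbf r_2,\qquad|\mathbf r|\le\mathcal X,\quad|\mathbf r_2|\le\sqrt{2\mathcal X\mathcal K}. \tag{2.10}$$

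**Lemma 2.4.** *Suppose that $u\le-1+\delta_0$ for $|x|\ge C\log y$, $y\geq2$. If $(z_0,y_0)\in S(u)$ and $y_0\ge2$, then $S(u)$ contains the cone*
$$|z-z_0|\le\kappa(y-y_0)-C'\log y,\qquad \kappa=1/(C'\log y).$$

*Proof.* Take $w=C\log y_0$ and a box of size $r=Kw$ directly above the point. By Lemma 2.3(a), $\int F(u_0)\,dz\le C/K$ at some height in the box. For large $K$, the Lipschitz function $u_0$ cannot take the value $-1+\delta_0$ on that segment. So the shadow widens by $r$ within height $Cr^2$, and we iterate. ∎

## 3. Asymptotic Behavior of Two-Layer Waves

Throughout this section $u$ is a two-layer wave. We first derive the logarithmic law for the distance between the layers near the axis. We then select a planar wave, and finally show that $u$ follows it almost up to the boundary of the shadow.

### 3.1. The distance between the layers

By (2.2) and the maximum principle between the layers,
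$$f\le y^{-1+\varepsilon}\qquad\text{for }|z|\le y^{0.9},\ y\text{ large}. \tag{3.1}$$

**Lemma 3.1.** *For every $\varepsilon>0$ and large $y$, we have $u\le-1+\delta_0$ when $|x|\ge(y+z^2)^\varepsilon$.*

*Proof.* Let $M(Y)$ be the supremum of $|x|$ over the points with $u(x,z,Y)\ge-1+\delta_0$ and $|z|\le\sqrt Y$. By monotonicity in $y$, it suffices to show that $M(Y)=Y^{o(1)}$.

Suppose $M(Y)\ge Y^\alpha$ along a sequence. Since $M=o(\sqrt Y)$ by (2.3), we can choose the sequence so that also $M(Y')\le2M(Y)\sqrt{Y'/Y}$ for $Y'\ge Y$. By Lemma 2.3, (2.10) and (3.1), the functions $H(\sqrt Yz,Yy)/M(Y)$ subconverge locally uniformly in $\{y>0\}$. The limit $h\geq0$ solves $h_{zz}+ch_y=0$.

By (2.3), $h$ vanishes on $z=0$, so $h\equiv0$ by the strong maximum principle. But $u$ is monotone in $x$, so $H\ge c'M(Y)$ at some point with $y=Y$ and $|z|\le\sqrt Y$. This is a contradiction. ∎

**Proposition 3.2.** *There are $a>0$ and a constant $k_0=k_0(F,c)$ such that, for $|z|\le y^{1/2+a}$,*
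$$u=g(l-|x|)+O(y^{-a}),\qquad2\mu l=\log y+k_0+O(y^{-a}),\qquad1-u_0\asymp y^{-1/2}.$$

*Proof.* The exponent $a>0$ may decrease from line to line, and $\varepsilon\ll a$.

*Step 1: the Toda equation.* In $\{|z|\le y^{0.6}\}$ we apply Lemma 2.3 with $w=y^\varepsilon$ and $r\asymp\sqrt y$. It gives the first assertion. It also shows that $l$ varies by $O(y^{-a})$ on boxes of size $y^{0.4}$.

Let $1-g(t)\sim a_0e^{-\mu t}$. If $l\le\mu^{-1}\log y$, we compare $1-u$ with multiples of $\cosh((\mu+O(y^{-a/2}))x)$ on $|x|\le l-\frac a{2\mu}\log y$. This gives
$$1-u=2a_0e^{-\mu l}\cosh(\mu x)\,(1+O(y^{-a/3})).$$
For larger $l$ we have $f\le y^{-2+\varepsilon}$. In both cases $f=2\mu^2a_0^2e^{-2\mu l}+O(y^{-1-a})$.

Now mollify (2.10) on boxes of size $y^{0.4}$, using a dyadic partition of unity in $y$. By Lemma 2.3 at that scale, the terms with $\mathbf r$ contribute $O(y^{-1.1})$. We obtain a smooth function $h=2\mu l-k_0+O(y^{-a})$ with $h_y\ge-Cy^{-1-a}$ and
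$$\mathcal Hh:=h_y+c^{-1}h_{zz}=e^{-h}+O(y^{-1-a}). \tag{3.2}$$

*Step 2: $e^{-h}\le C/y$ for $|z|\le y^{0.55}$.* Suppose not. The usual point selection gives points $P_k$ with $\lambda_k^2:=e^{h(P_k)}\ll y_k$ and $h\ge h(P_k)-\log4$ on boxes of size $k\lambda_k$. We rescale $h-h(P_k)$ parabolically by $\lambda_k$. By the Harnack inequality and monotonicity, we obtain an entire solution $h_\infty$ of $\mathcal Hh=e^{-h}$. It is bounded below and nondecreasing in $y$.

Its limit as $y\to-\infty$ solves $h''=ce^{-h}$ and is bounded below, so it grows linearly at both ends. Hence for large $M$ we have $h_\infty(\pm CM,\cdot)\ge M$.

In the rescaled variables, $M-1-C'e^{-M}(C^2M^2-z^2)$ is a strict stationary subsolution on $|z|\le CM$. By monotonicity, it lies below $h-h(P_k)$ on both sides of this strip at all heights above $P_k$. By (2.2), it also lies below $h-h(P_k)$ at the height $y_k^{1+\varepsilon}$. The maximum principle gives $h_\infty(0,0)\ge M-2$, a contradiction.

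*Step 3: an upper bound.* Put $q=h-\log y\ge-C$. Let $\bar q(y)$ be its mean with respect to the centered Gaussian $\gamma_y$ of variance $2y/c$. Here and below, the cutoffs needed in such means cause negligible errors. By (3.2),
$$y\bar q'=\int e^{-q}d\gamma_y-1+O(y^{-a}). \tag{3.3}$$
Equation (3.2) also gives $q_{zz}\le C/y$, and therefore $q(z)\le2q(z')+C+C(z-z')^2/y$.

Thus, if $\bar q$ is large, then $q$ is large on most of the Gaussian mass, and $y\bar q'\le-\frac13$. It follows that $\bar q\le C$, and $q\le C$ for $|z|\le\sqrt y$. Monotonicity in $y$ now gives
$$-C\le q\le C+\log(1+z^2/y). \tag{3.4}$$

*Step 4: concavity.* On each dyadic box, solve (3.2) without the error term, using the boundary values of $h$. By Step 2, the solution differs from $h$ by $O(y^{-a})$. After patching these solutions, we may assume that the error in (3.2) has $y$-derivative $O(y^{-2-a})$. By interpolation, the bound $h_y\ge-Cy^{-1-a}$ persists with a smaller $a$. Then $p=h_y$ satisfies
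$$\mathcal Hp=-e^{-h}p+O(y^{-2-a}).$$

Fix $\delta\ll a$ and let $|z|\le y^{1/2+\delta}$. By (3.4), $p(z,y')\ge c'/y'$ at some height $y'>y$ with $y'\asymp y+z^2$. By interior estimates, this remains true on a horizontal interval of length $c'\sqrt{y'}$. Up to small errors $p$ is a nonnegative supersolution of $\mathcal H$, so $p(z,y)\ge c'/(y+z^2)$.

Hence $\Sigma=\log p+h$ is well defined, $|\Sigma|\le C+C\log(1+z^2/y)$, and
$$\mathcal H\Sigma=-c^{-1}(p_z/p)^2+O(y^{-1-a/2}). \tag{3.5}$$
The Gaussian mean of $\Sigma$ is bounded, so $\int^\infty\!\int(p_z/p)^2d\gamma_y\,dy<\infty$. Therefore $p_z=0$ in every limit of the parabolic rescalings of $h$. In such a limit $e^{-h}=-\mathcal Hp/p$ does not depend on $z$, and hence $\Sigma=0$.

Now integrate (3.5) against the heat kernel with pole $(z,y)$, up to infinite height. This gives $\Sigma\ge-Cy^{-a/2}$ for $|z|\le y^{1/2+\delta/2}$. By (3.2), it follows that $q_{zz}\le Cy^{-1-a/2}$ there.

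Since $q\ge-C$ and $q(0,y)\le C$, this almost concave function satisfies $q(z,y)=q(0,y)+O(y^{-\delta/4})$ for $|z|\le y^{1/2+\delta/4}$. Then (3.3) gives $(ye^{\bar q})'=1+O(y^{-\delta/4})$. So $q=O(y^{-\delta/4})$ in that region. ∎

### 3.2. Barriers built from a planar wave

Let $W=W(x,y)$ be a planar wave, written in its sheared coordinates.

**Lemma 3.3.** *For large $y$, we have $W_y\le C/y$ and $|W_{yy}|\le y^{-2+\varepsilon}$ everywhere. On each set $\{|W|\le1-\delta\}$ we have $W_y\asymp1/y$.*

*Proof.* For $m=-\int_0^\infty W_xW_y\,dx$, the identity (2.7) reads $(1+b^2)m'+cm=f$. Proposition 3.2 gives $f\asymp1/y$, so $m\asymp1/y$. The Harnack inequality and (2.4) yield the bounds on $W_y$.

The maximum principle between the layers gives $W_y(0,y)\le y^{-3/2+\varepsilon/2}$. Hence $f'$ and $m'$ are $O(y^{-2+\varepsilon/2})$. The same bound then holds for
$$-\int_0^\infty W_xW_{yy}\,dx=m'-\tfrac12W_y(0,y)^2.$$
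Moreover, $\mathcal LW_{yy}-F''(W)W_{yy}=F'''(W)W_y^2=O(y^{-2})$.

Suppose $y^{2-\varepsilon}|W_{yy}|$ were unbounded. Normalizing $W_{yy}$ at almost maximal points would give a nonzero bounded solution of the linearized equation at a profile. It would be orthogonal to $g'$ if the profile is nonconstant. No such solution exists. ∎

**Lemma 3.4.** *Let $\theta=y+\tau(z,y)$ be large, and let $\mathfrak m>0$ with $\mathfrak m/\theta$ small. Suppose that $\log\theta$ and $\log\mathfrak m$ have small first and second derivatives, and that*
$$\pm\mathcal L\tau\ge\mathfrak m\ge\theta^{-1+2\varepsilon}(|\nabla\tau|+|\nabla\tau|^2).$$
*Then $W(x,\theta)\mp\varepsilon_1\mathfrak m/\theta$ is a flat subsolution (upper signs) or supersolution (lower signs). Here $\varepsilon_1$ is a small constant.*

*Proof.* The function $W(x,\theta)$ has error $W_y\mathcal L\tau+O(\theta^{-2+\varepsilon})(|\nabla\tau|+|\nabla\tau|^2)$. On the layer the first term dominates. Off the layer the additive correction dominates. ∎

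### 3.3. Selection of the planar wave

**Proposition 3.5.** *There are a planar wave $W$ and $\delta>0$ with the following property. For every $t>0$, up to negligible errors,*
$$W(x,y-t)\le u\le W(x,y+t)\qquad\text{for }|z|\le y^{1/2+\delta},\ y\text{ large}.$$

*Proof.* Let $W$ be any planar wave, and fix $\varepsilon\ll\delta\ll a$. On $\{|W|\le1-\delta_0/2\}$ define $\tau$ by $u=W(x,y+\tau)$. Proposition 3.2 applies to both waves, so $|\tau|\le Cy^{1-a}$ for $|z|\le y^{1/2+2\delta}$. Let
$$E(Y)=\min_{p,t}\ \sup\Big\{\frac{|\tau-pz-t|}{1+z^2/Y}:\ Y\le y\le2Y,\ |z|\le Y^{1/2+\delta}\Big\},$$
and let $(p(Y),t(Y))$ be a minimizer. Fix a large $\Lambda$. Put
$$p=p(\Lambda Y),\quad t=t(\Lambda Y),\quad \Theta=Y^{3\varepsilon}(p^2+|p|)+Y^{-1},\quad E'=E(\Lambda Y)+\Theta.$$
We claim that, for large $Y$,
$$E(Y)\le C\Lambda^{-1}E(\Lambda Y)+C_\Lambda\Theta,\qquad\sqrt Y|p(Y)-p|+|t(Y)-t|\le C_\Lambda E'. \tag{3.6}$$

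Near the height $Y_1=\frac32\Lambda Y$, divide $u-W(x,y+pz+t)$ by $E'(1+z^2/Y)/Y$. Every local limit is a bounded solution of the linearized equation at a profile, hence a multiple of $g'$. So at that height $\tau$ is independent of $x$ up to $o(E')(1+z^2/Y)$. Off the layer there is an additive error $o(E'/Y)(1+z^2/Y)$.

Let $h(z,y)$ solve $\mathcal Lh=0$ for $y<Y_1$. As boundary values we take those of $\tau-pz-t$ on $\{W=0\}$, cut off beyond $Z=\frac12(\Lambda Y)^{1/2+\delta}$. With $s=Y_1-y$, we have $|\nabla h|\le CY^{2\delta}E'(1+s)^{-1/2}$.

We apply Lemmas 3.4 and 2.1 in $\{|z|<Z,\ Y/2<y<Y_1\}$. The shift is $pz+t+h\pm\zeta$, where $\zeta$ is the sum of three terms.

- The first is $o(E')(1+(z^2+Cs)/Y)(2-e^{-ks})$, with $k$ small. It covers the errors on the top.
- The second is $Y^{1-a/2}e^{Cs/Y}\cosh(z/\sqrt Y)/\cosh(Z/\sqrt Y)$. It covers the sides and is negligible for $|z|\le Y^{1/2+\delta}$.
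- The third is a function of $y$ that absorbs $Y^{-1+2\varepsilon}(|p|+p^2+|\nabla h|+|\nabla h|^2)+Y^{-2}$. Integration in $y$ bounds it by $C_\Lambda\Theta+o(E')$, because $E'\le CY^{1-a}$.

Hence, for $Y\le y\le2Y$,
$$|\tau-pz-t-h|\le\big(o(E')+C_\Lambda\Theta\big)(1+z^2/Y).$$
By interior estimates and quadratic growth, $h$ differs there from an affine function of $z$ by at most $C\Lambda^{-1}E(\Lambda Y)(1+z^2/Y)$. This proves (3.6).

We start with $W=W_0$. Initially $E\le CY^{1-a}$ and $|p|\le CY^{\gamma}$ with $\gamma=\frac12-a$. Iterating (3.6) toward infinity gives $E\le CY^{2\gamma+3\varepsilon}$. Then the increments of $p$ are $O(Y^{2\gamma+3\varepsilon-1/2})$, which lowers $\gamma$. After finitely many rounds, $p(Y)$ converges to some $b$, and $\tau=bz+O(y^{C\varepsilon})$ for $|z|\le\sqrt y$.

The same conclusion holds for $W_b$ in place of $u$. The slope is again $b$, since $W_b$ is invariant along its ridge.

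We now repeat the argument with $W=W_b$, starting from $|p(Y)|\le Y^{-1/2+C\varepsilon}$. Then (3.6) gives $E\le Y^{-1/2+C\varepsilon}$ and $|p|\le Y^{-1+C\varepsilon}$, and $t(Y)$ converges. We translate $W_b$ by this limit and apply (2.4). ∎

From now on $W$ denotes this wave, and we use its sheared coordinates.

### 3.4. The wave away from its edges

**Lemma 3.6.** *We have $u\le W+Ce^{-\beta y}$ for large $y$ and all $x,z$. The shadow of $u$ is bounded below in $y$.*

*Proof.* Let $t>0$, $Z=Y^{1/2+\delta}$, and
$$\zeta=Y^2\,\frac{\cosh(z/\sqrt Y)}{\cosh(Z/\sqrt Y)}\exp\Big(\frac{Y-y}{Y^{1-\delta/2}}+1-\sqrt{y/Y}\Big).$$
In $\{\zeta<Y^2,\ y_0<y<Y\}$, Lemma 3.4 gives a supersolution with shift $\zeta+t(1+y^{-1/2})$. Here $y_0$ is large and independent of $t$ and $Y$.

This supersolution lies above $u$ on the top by Proposition 3.5. It lies above $u$ on the sides because $u(x,z,y)\le u(x,z,Z^2)$. We apply Lemma 2.1, let $Y\to\infty$, and then let $t\to0$. This proves the first statement.

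It follows that, below a fixed height, $u_0\le1-c'$ and $u$ has bounded width. If the shadow reached far below that height, it would contain a long vertical segment on which $f\ge c'$. This contradicts Lemma 2.3(a) for large $r$. ∎

In particular Lemma 2.4 applies to $u$.

Fix $0<\alpha<\delta$. Given a small $\varepsilon_0>0$, take $\varepsilon\ll\alpha\varepsilon_0$. For $z_*\in\mathbb R$ and large $y_*$, put $s=y-y_*$, $s_0=y_*^{\varepsilon_0}$, and
$$\zeta=y\exp\Big(\frac{(z-z_*)^2}{s^{1+\alpha}}-s^\alpha+s_0^\alpha\Big),\qquad\Omega(z_*,y_*)=\{s>s_0,\ \zeta<y-y^{1-\varepsilon}\}.$$
This region lies in $\{|z-z_*|\le s^{1/2+\alpha}\}$.

**Lemma 3.7.** *Let $v$ be a solution for $y<Y$. Suppose that, within distance $\log^2y$ of $\Omega(z_*,y_*)$,*
$$v\ge1-\delta_0/2\quad\text{for }|x|\le\tfrac{1-\varepsilon/2}{2\mu}\log y. \tag{3.7}$$
*Suppose also that $v\ge W(x,Y-t)-Y^{-10}$ over $\Omega\cap\{y=Y\}$, where $1/Y\le t\le1$. Then over $\Omega\cap\{y<Y\}$,*
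$$v\ge W(x,y-\zeta-2t)-\zeta/y-t.$$

*Proof.* Direct computation gives
$$-\mathcal L\zeta\ge c'\zeta\big((z-z_*)^2s^{-2-\alpha}+s^{\alpha-1}\big).$$
Since $y^{C\varepsilon}\le s^\alpha$, Lemma 3.4 applies with $\tau=-\zeta-t(1+y^{-1/2})$.

Near the lateral boundary, the layer of this subsolution lies at $|x|=\frac{1-\varepsilon}{2\mu}\log y+O(1)$. So the subsolution lies below $v$ on that boundary, by (3.7) and (2.4). Now apply Lemma 2.1. ∎

**Proposition 3.8.** *Let $\varepsilon_0>0$ and let $y_0$ be large. If $(z_1,y_0),(z_2,y_0)\in S(u)$, then $u-W$ is negligible for $z_1\le z\le z_2$ and $y\ge y_0+y_0^{3\varepsilon_0}$. The bounds are uniform in $z_1,z_2,y_0$.*

*Proof.* We show that (3.7) holds for $u$ and $\Omega(z_1,y_*)$, for every $y_*\ge y_0$. For large $y_*$ this follows from Proposition 3.5.

Suppose it holds for $y_*+1$. By Proposition 3.5, Lemma 3.7 applies with $Y\to\infty$ and $t\to0$. Let $P$ be a point within distance $\log^2y$ of $\Omega(z_1,y_*)$, and let $P'$ lie at distance $s^{1-\alpha/2}$ above it. The function $\zeta$ belonging to $y_*+1$ is negligible at $P'$. Hence $2\mu l(P')\ge\log y-C$.

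By Lemma 2.4, a box of size $c'\sqrt s$ around $P$ lies in the shadow. Then (2.6), with $w=C\log y$, gives $l(P)\ge l(P')-o(1)$. This proves (3.7) for $y_*$.

Lemmas 3.6 and 3.7 with $y_*=y_0$ now give the result above $z_1$, and likewise above $z_2$. Between these two rays we apply Corollary 2.2, starting from Proposition 3.5 at large heights. ∎

**Lemma 3.9.** *Let $u,v$ be two-layer waves with the same $W$. Suppose that $u-v$ is negligible, and that $v_y\ge y^{-2}$ on the layer of $v$ for large $y$. Then $u=v$.*

*Proof.* Put $v_t=v(x,z,y+t)$. For each $t>0$, we have $v_t>u$ on the layers at large heights, uniformly in $z$.

At bounded heights, the set $\{u\ge-1+\delta_0\}$ is bounded in $x$ and bounded below in $y$, by Lemma 3.6. By Proposition 3.8, $v_t\to1$ uniformly on this set as $t\to\infty$. So (2.4) gives $u\le v_t$ for large $t$.

Now decrease $t$. Suppose the inequality first fails below some $t_*>0$. Then there are points of almost contact at bounded heights, with $u\ge-1+\delta_0$. After translation in $z$, the limits of $u$ and $v_{t_*}$ coincide by the strong maximum principle. But above the contact point, the limits of $u$ and $v$ both differ negligibly from $W$. This is a contradiction. Hence $u\le v$, and $v\le u$ follows by symmetry. ∎

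## 4. The Wave with One Edge

Fix $W=W_b$ and use its sheared coordinates.

### 4.1. Existence

**Proposition 4.1.** *There is a two-layer wave $R<W$, asymptotic to $W$ in the sense of Proposition 3.5, with $R_z<0$. Its shadow has the form $\{z\le\rho(y)\}$, with $\rho(y)<\infty$. Moreover $R\to W$ as $z\to-\infty$, and $R\to-1$ as $z\to+\infty$.*

*Proof.* The function $B=\min\{W,g(-z)\}$ is a supersolution. Let $R_j$ be the maximal solution below $B$ in $\{y<j\}$, with boundary values $B$. It is the limit of the parabolic flow starting from $B$. It is even in $x$, nonincreasing in $|x|$ and $z$, and nondecreasing in $y$.

As $z\to+\infty$, $R_j\to-1$. As $z\to-\infty$, it tends to a solution which equals $W$ on the top. By Lemma 2.1, this limit is positive at $(0,y_1)$, for some $y_1$ independent of $j$. We translate in $z$ so that $R_j(0,0,y_1)=0$.

The identity (2.7) holds for $R_j$. Since $R_j$ is monotone in both $z$ and $y$, we have $\iint|m_1|\le Cwr^2$ and $\iint m_2\le Cwr$ on boxes of size $r$. So the mean of $f$ is at most $Cw/r^2$, without any use of (2.1).

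Therefore Lemma 2.4 holds for $R_j$ below the height $j-C\log^2j$, and the shadow contains a cone above $(0,y_1)$. In particular, the boundary values of $R_j$ differ negligibly from $W$ for $|z|\le j^{0.7}$. Applying the bound on $f$ in a box below and to the right of a given point, we also get
$$1-R_j(0,z,y)\le C\sqrt{\log y/y}\qquad(|z|\le y^{0.7},\ C\le y\le j/2). \tag{4.1}$$

We claim that (3.7) holds for $|z|\le y^{0.6}$ and large $y$, uniformly in $j$. By monotonicity it suffices to show the following for $y_0\le j/2$ and a small fixed $\delta'$. If $R_j(x_1,z_0,y_0)\le1-\delta'$ and $|z_0|\le 2y_0^{0.6}$, then $x_1\ge\frac{1-\varepsilon/4}{2\mu}\log y_0$.

Suppose that $x_1$ is smaller. Let $\mu'>\mu$ be close to $\mu$. For small $\delta'$, the function $\min\{1-R_j,\delta'\}$ is a supersolution of $\mathcal L-\mu'^2$. It equals $\delta'$ on $\{x\ge x_1,\ z\ge z_0,\ y\le y_0\}$. Comparison with the heat kernel at time $x_1/2\mu'$ gives
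$$1-R_j\ge c'e^{-\mu'x_1}/\log y_0$$
at a point with $x=0$, at distance $O(\log^2y_0)$ below and to the right. This contradicts (4.1), and the claim follows.

Lemma 3.7 now applies with $z_*=0$, a fixed $y_*$, $Y=j$ and $t=1/j$. Thus a subsequential limit $R\le W$ differs negligibly from $W$ for $|z|\le\sqrt y$. By Theorem B it is a wave. Also $R\ne W$, since $R(0,0,y_1)=0$.

Suppose $\rho(y)=\infty$ for some $y$. Then $R-W$ is negligible by Proposition 3.8, which contradicts Lemma 3.9. So $\rho$ is finite. It follows that $R_z<0$, and that $R\to-1$ as $z\to+\infty$. The limit as $z\to-\infty$ is $W$, by Lemma 3.9. ∎

### 4.2. The shape of the edge

In the rest of this section and in Section 5, heights are of order $Y\gg1$, and $w=\log Y$. For $x\ge0$ we write
$$\psi=-R_x\ge0,\qquad\varphi=-R_z>0.$$

**Lemma 4.2.** *There is $s'>0$ with the following property. Let $R(x_0,z_0,y_0)\ge-1+\delta_0$ with $0\le x_0\le s'w$, and let $\delta>0$. Then $R\ge1-\delta$ on*
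$$\{y\ge y_0+C,\ \ z\le z_0-C,\ \ |x|\le x_0-C+s'\min(z_0-z,w)\},$$
*where $C=C(\delta)$.*

*Proof.* The function $R$ is monotone in each variable, and $|\nabla R|$ is bounded below away from the wells. So $R$ is as close to $1$ as we wish at $((x_0-C)_+,z_0-C,y_0+C)$, if $C$ is large. By the Harnack inequality for $1-R$, the same holds on a ball of any fixed radius. This supplies the boundary condition at $D=0$ for the barriers below.

Let $w'=C_0w$. For $D=z_1+v(y-y_0)-z\ge0$ and $y_0+C\le y\le Y_1$, put
$$h=h_0+s_0A(y)\,w'\tanh(D/w')+e^{-kD}-\epsilon(Y_1-y),\qquad d_\pm=\frac{h\mp x}{\sqrt{1+|\nabla h|^2}},$$
$$V=g(d_+)+g(d_-)-1-\varepsilon_1\mathcal Lh .$$
Here $s_0\ll\varepsilon_1\ll1$, $k\ll s_0\inf A$, and $h_0$ is at least a large constant.

For both choices of parameters below,
$$\mathcal Lh\ge c'\big(|\nabla^2h|+|\nabla^3h|+k^2e^{-kD}+Y^{-\varepsilon}\big),$$
and $\log\mathcal Lh$ has small derivatives. We take $\varepsilon$ so small that $e^{-\mu h}\ll\mathcal Lh$.

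The error of $g(d_\pm)$ is $g'(d_\pm)\mathcal Lh/\sqrt{1+|\nabla h|^2}+O(s_0\mathcal Lh)$. The interaction of the two terms is $O(e^{-\mu h})$. Hence $V$ is a flat subsolution.

*First choice.* Let $v=\kappa/2$, with $\kappa$ as in Lemma 2.4, and take $C_0$ so that $cv\ge8/w'$. Let
$$A=1,\qquad\epsilon=Y^{-\varepsilon},\qquad Y_1=y_0+Y^{\varepsilon/2},\qquad z_1=z_0-Cw,$$
and let $h_0$ be constant. The side $D=0$ lies well inside the shadow. On the top, $R-W$ is negligible for $D\ge0$, by Proposition 3.8. So $V\le R$ there if $s_0$ is small.

Lemma 2.1 and (2.4) now give constants $c_1,C_1$ such that
$$R\ge1-Y^{-c'}\quad\text{for }|x|\le c_1w,\ z\le z_0,\ y=y_0+C_1w^2. \tag{4.2}$$

*Second choice.* Let $v=\epsilon=0$ and
$$Y_1=y_0+C_1w^2,\qquad A=\exp\frac{8(y-Y_1)}{c\,w'^2},\qquad z_1=z_0-C.$$
Let $h_0$ be the larger of $x_0-C$ and the large constant above. Take $s_0$ and $s'$ so small that $h\le c_1w/2$. Then $V\le R$ on the top by (4.2). Since $A$ is bounded below by a constant, Lemma 2.1 gives the result. ∎

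**Proposition 4.3.** *We have $R_y\to0$ uniformly as $y\to\infty$. Consequently $R$ is flat at large heights, $\psi+\varphi\ge c'$ on its layer, and $\rho'\to0$.*

*Proof.* Consider the limits of $R(P_j+\cdot)$ with $y_j\to\infty$ and $x_j\ge0$. Let $\mathcal V_1$ be the closure of the set of translates of the limits with $x_j$ bounded. Let $\mathcal V_2$ be the set of limits with $x_j\to\infty$. Put $\partial=-\partial_z$ on $\mathcal V_1$, and $\partial=-\partial_x-\partial_z$ on $\mathcal V_2$. Both classes are compact and translation invariant, and $\partial V\ge0$.

We claim that $\partial V\ge c'$ on the layers. Otherwise some $V$ with a nonempty layer has $\partial V\equiv0$.

In $\mathcal V_1$, Lemma 4.2 and invariance in $z$ would give $V\ge1-\delta$ on an upper half-space. By Lemma 2.1 this would hold everywhere, which is impossible. In $\mathcal V_2$, $V$ would be a nonconstant function of $y$ alone, contrary to (2.1).

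So the supremum $M$ of $V_y/\partial V$ over all layers in a class is finite and attained. By (2.4), $V_y\le M\partial V$ everywhere. By the strong maximum principle, $V_y\equiv M\partial V$ for some $V$ with a nonempty layer.

The zero set of this $V$ is an entire Lipschitz graph in the direction $\partial$. If $M>0$, every vertical line crosses it, with $V_y\ge c'M$ at the crossing. Then $\int_{D\times\mathbb R}V_y^2\ge c''|D|$, contrary to (2.1). Hence $M=0$.

The remaining statements follow from the convergence to profiles quoted in Section 2.1. For the last one, note that a nonconstant even profile depends on $z$ only. ∎

Together with Proposition 3.8, Lemma 4.2 and (2.4), this gives the following for every $\varepsilon>0$:
$$R-W\text{ is negligible for }z\le\rho(y)-Y^\varepsilon,\qquad R+1\text{ is negligible for }z\ge\rho(y)+Y^\varepsilon, \tag{4.3}$$
$$R\ge1-\delta_0\quad\text{for }z\le\rho(y)-w/2,\ |x|\le c'w. \tag{4.4}$$

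### 4.3. The linearized equation near the edge

We need Harnack inequalities which lose only a small power of $Y$ over distances of order $w$.

**Lemma 4.4.** *Let $P,Q$ be points on the layer of $R$.*

*(i) Suppose $|z_Q-z_P|\le dw$ and $y_Q-y_P=Tw$, where $d$ and $T\ge C(d+1)$ are fixed. Let $f\ge0$ be even in $x$, with $|\mathcal Lf-F''(R)f|\le\nu$. Then*
$$f(Q)\le Y^{C(d^2+1)/T}(f(P)+\nu).$$
*An additional error $C\min(f,f^2)$ in the equation is allowed if this bound is $o(1)$. The inequality also holds for $f=\psi$ if both points have $x>0$ and $z\le\rho(y)-w$.*

*(ii) For fixed $K,N,\varepsilon$ and $|P-Q|\le Kw$, we have $\varphi(P)\le Y^\varepsilon\varphi(Q)+Y^{-N}$.*

*Proof.* (i) Consider a positive entire solution at a profile. By (2.5), it increases by at most the factor $e^{c/4}$ when one moves up by $L$ and sideways by at most $\sqrt L$ along the zero plane. By compactness, the same holds for $f+C_L\nu$ along $\{R=0\}$, with a constant independent of $L$, once $Y$ is large.

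The horizontal sections of $\{R=0,\ x\ge0\}$ are monotone curves of width $O(w)$. They move with speed $o(1)$. So we can join $P$ to $Q$ by $C(d+1)^2w/T$ such steps, with $\sqrt L\asymp T/(d+1)$. For $\psi$, the steps stay away from $x=0$ by (4.4).

(ii) Assume $\varphi(P)\ge Y^{-N}$. Fix a small $\theta$ and a large $T$. Put $\alpha=\theta/\sqrt T$ and $\gamma=C_1\alpha^2$. Let $\omega$ be continuous with $\omega(0)=0$, and with slopes $\beta,\gamma,-\beta$ on $(-\infty,0)$, $(0,Tw)$, $(Tw,\infty)$. Let $P'$ maximize
$$\varphi(P')\exp\big(-\alpha|z'-z_P|+\omega(y'-y_P)\big).$$
Then $|P'-P|=O(w)$, and $\varphi/\varphi(P')$ converges near $P'$ to a positive solution at a profile.

This limit grows slowly in all directions. So $P'$ stays at bounded distance from the layer, and only exponents on the circle in (2.5) occur. These exponents are small, and the horizontal one is $O(\alpha)$ plus a bounded multiple of the vertical one. Hence the vertical exponent is $O(\alpha^2)$. For large $C_1$ this forces $y'=y_P+Tw+O(1)$. Writing $|z'-z_P|=dw$, we obtain
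$$\varphi(P')\ge c'Y^{\alpha d-C_1\theta^2}\varphi(P).$$

If $d\le(C_1+2)\theta\sqrt T$ and $T$ is large, then (i) gives $\varphi(P')\le Y^{C\theta^2}\varphi(Q)$, and we are done. Otherwise $\varphi(P')\ge Y^{\theta^2}\varphi(P)$. In that case we repeat the argument from $P'$ with a much larger $T$. Since $\varphi$ is bounded, the second alternative occurs at most $N/\theta^2+1$ times. ∎

Every $z$-interval of length $Cw$ in the shadow contains a point where the zero curve has slope at most one. There $\psi\ge c'$. So (i) gives
$$\psi\ge Y^{-o(1)}\quad\text{on the layer, for }z\le\rho(y)-w. \tag{4.5}$$

The next lemma says that perturbations supported behind the edge decay. Fix a small $\varepsilon>0$, and put $T_1=Y^{3\varepsilon}$.

**Lemma 4.5.** *Let $0\le f\le m$ satisfy $\mathcal Lf\ge F''(R)f-\varrho$ for $x>0$ and $y_0-w^2<y<y_0+T_1$. Suppose that $f\le\varrho$ wherever $x=0$, $x\ge w^2$ or $z\le\rho(y)-Y^\varepsilon$. Suppose also that $f\le Y^{\varepsilon/2}m\psi+\varrho$ on the top. Then at the height $y_0$,*
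$$f\le Y^{-\varepsilon}m+CT_1\varrho .$$

*Proof.* Rotation about a vertical axis produces a solution of the linearized equation. Adding multiples of the translations, we obtain the solution
$$\chi=(z-z_0)\psi+(w^2-x)\varphi+(|b|w^2+bx)R_y,\qquad z_0=\rho(y_0-w^2)-Y^\varepsilon .$$
In the domain $\{0<x<w^2,\ z>\rho(y)-Y^\varepsilon\}$ we have $\chi\ge(z-z_0)\psi\ge0$. By Lemma 2.4, $\chi\ge c'(T_1/w)\psi$ on the top. At the height $y_0$ we have $\chi\le CY^\varepsilon$.

The function
$$CY^{\varepsilon/2}m\,\frac w{T_1}\,\chi+C\varrho\big(1+C't(\psi+\varphi)\big)$$
is a supersolution of the parabolic equation with source $\varrho$. It dominates $f$ on the top and on the sides. We apply the linear part of Lemma 2.1 to the difference, with $T_*\le CT_1$. ∎

**Corollary 4.6.** *At large heights, $R_y\ge y^{-2}$ on the layer of $R$.*

*Proof.* Let $f=(c_0\psi/Y-R_y)_+$ with $c_0$ small. It vanishes on $x=0$. It is negligible for $z\le\rho(y)-Y^\varepsilon$, by (4.3), Lemma 3.3 and (2.4). So Lemma 4.5 gives $f\le CY^{-1-\varepsilon}$.

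Hence $R_y\ge c'/Y$ at the layer points where $\psi\ge c'$. Lemma 4.4(i) carries this bound to all layer points, with a loss $Y^{o(1)}$. ∎

## 5. Uniqueness of the Edge

Let $u$ be a two-layer wave asymptotic to $W$. Put $\rho_u(y)=\sup\{z:(z,y)\in S(u)\}$.

**Proposition 5.1.** *There is $\sigma\in(-\infty,\infty]$ such that $u-R^\sigma$ is negligible in $\{z\ge0\}$.*

If $\rho_u(y)=\infty$ for some $y$, then Proposition 3.8 gives the result with $\sigma=\infty$. So we assume that $\rho_u$ is finite. By Lemma 2.4, $\rho_u(y)\ge c'y/\log y$.

We trap $u$ between two translates of $R$ and show that one of them can always be improved. Fix a large $N$ and put $\nu=Y^{-N}$. Exponents written $Y^C$ do not depend on $N$. We say that $(\sigma_-,\sigma_+,s)$ is *admissible* at a given height if, at that height,
$$u\ge R^{\sigma_-}(x,z,y-s)-\nu\ \text{ for }z\ge0,\qquad u\le R^{\sigma_+}(x,z,y+s)+\nu\ \text{ for all }z.$$

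Lemma 3.6, Proposition 3.8, (4.3) and Corollary 2.2 provide an admissible triple at the height $Y-2Y^\varepsilon$, with
$$0<\sigma_+-\sigma_-\le CY^\varepsilon,\qquad s\le Y^C\nu. \tag{5.1}$$
Indeed, at the height $Y+Y^\varepsilon$ we place the edge of $R^{\sigma_-}$ at $\rho_u(Y)-2Y^\varepsilon$. At the height $Y-Y^\varepsilon$ we place the edge of $R^{\sigma_+}$ at $\rho_u(Y)+3Y^\varepsilon$. The bound $\rho'\le1$ then gives (5.1).

Here and below, the lower bounds hold on the side $z=0$ because $u-W$ is negligible there and $R\le W$.

**Lemma 5.2.** *Let $T=Y^{4\varepsilon}$, $\ell=\min\{\sigma_+-\sigma_-,1\}$ and $\eta=Y^{-5\varepsilon}\ell$. Suppose that a triple satisfying (5.1) is admissible at some height. Then at the height $10T$ lower, one of the triples*
$$(\sigma_-+\eta,\ \sigma_+,\ s+Y^C\nu),\qquad(\sigma_-,\ \sigma_+-\eta,\ s+Y^C\nu)$$
*is admissible.*

*Proof.* We measure heights by a coordinate $t$ for which the given height is $t=10T$. Let $V_\pm=R^{\sigma_\pm}(x,z,y\pm s)$, with corresponding functions $\varphi_\pm$ and $\rho_\pm$. By Corollary 2.2, for $z\geq 0$ and $-2T\le t\le10T$,
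$$V_--\nu_1/2\le u\le V_++\nu_1/2,\qquad\nu_1=CY^3\nu .$$
Put $f_-=V_-^{\eta}-u$ and $f_+=u-V_+^{-\eta}$. Then $f_\pm\le C\eta\varphi_\pm+\nu_1/2$.

It suffices to prove that $f_-\le Y^C\nu$ for $|t|\le T$, or that $f_+\le Y^C\nu$ for $2T\le t\le3T$. Indeed, Corollary 2.2 carries such a bound down to $t=0$. Corollary 4.6 and (2.4) then turn the error into an increase of $s$. Suppose that both bounds fail.

Call a point *low* if it lies on the layer of $V_-$, has $t\ge-2T$, and satisfies $f_->\nu_1$. Call it *high* if it lies on the layer of $V_+$, has $t\ge\frac32T$, and satisfies $f_+>\nu_1$. By (4.3), such points lie within $Y^\varepsilon$ of the corresponding edge.

Fix $K=K(N)$ large. Join two low points, or two high points, if their projections to the $(z,y)$-plane are at most $Kw$ apart. Say that a low or high point is *near the edge* if $z\ge\rho_-(y)-Kw$ or $z\ge\rho_+(y)-Kw$, respectively.

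*Step 1: chains reach the edge.* By (2.4) we can choose a low point $P$, essentially in $|t|\le T$, with $f_-(P)>Y^C\nu$. We claim that its component contains a point near the edge in every range of heights of length $T$ between $2T$ and $9T$.

Let $\mathcal G$ be the $Kw/2$-neighborhood of the projection of this component. By (2.4), $f_-\le2\nu_1$ over $\partial\mathcal G$. So the function $f=(f_--2\nu_1)_+\mathbf 1_{\mathcal G}$ satisfies
$$\mathcal Lf\ge F''(V_-)f-C(\eta m+\nu_1)$$
in any slab where $f\le m$.

Suppose that in some range no point of the component is near the edge. By (4.4) and (2.4), $f\le Y^{-c_0}m+C\nu_1$ on $x=0$, for a fixed $c_0>0$. We take $\varepsilon<c_0/5$. By (4.5) and (2.4), the condition on the top in Lemma 4.5 holds as well. So that lemma applies with $\varrho=CY^{-5\varepsilon}m+C\nu_1$.

Each descent by $T_1$ therefore replaces $m$ by $2Y^{-\varepsilon}m+Y^C\nu$. After $2N/\varepsilon$ descents, which fit in the range, we have $f\le Y^C\nu$. Corollary 2.2 over $\mathcal G$ then gives $f_-(P)\le Y^C\nu$, a contradiction.

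The same argument applies to high points. We obtain two polygonal lines with steps of length at most $Kw$:

- a line $\Gamma_-$ of low points, from a point with $t\le T+O(w)$ to a point $(z_1,y_1)$ near the edge with $6T\le t\le7T$;
- a line $\Gamma_+$ of high points, joining two points $Q_2,Q_3$ near the edge, with $4T\le t\le5T$ and $8T\le t\le9T$, respectively.

*Step 2: low and high points are far apart.* At a low point we have $\nu_1\le C\eta\varphi_-$ and $u-V_-\le C\eta\varphi_-$. We apply Lemma 4.4(i) to $u-V_-+\nu_1$, and Lemma 4.4(ii) to $\varphi_-$. For a suitable constant $K'$ this gives
$$|u-V_-|\le CY^{2\varepsilon}\eta\,\varphi_- \tag{5.2}$$
on the layer of $V_-$, over the square of half-side $20Kw$ centered $K'w$ above the point. Above a high point we get, in the same way,
$$|u-V_+|\le CY^{2\varepsilon}\eta\,\varphi_+\quad\text{on the layer of }V_+. \tag{5.3}$$
By the Harnack inequality, both estimates extend to any fixed distance from those layer points.

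Suppose a low point and a high point were within $10Kw$ of each other. In the intersection of their squares, choose $(z,y)$ so that $V_-$ has a zero $x_->0$ at which $-\partial_xV_-\ge c'$. Then $V_+$ has a zero $x_+\ge x_-$.

By (5.2) and flatness, $u\le-\frac12$ for $x\ge x_-+C$. By (5.3), this forces $x_+\le x_-+C$. So both estimates hold at $x_-$, and they give
$$V_+-V_-\le CY^{-3\varepsilon}\ell(\varphi_-+\varphi_+).$$
On the other hand, the Harnack inequality gives $V_+-V_-\ge c'\ell(\varphi_-+\varphi_+)$. This is a contradiction.

*Step 3: the chains must cross.* Let $z_e=\rho_-(y_1+K'w)+C$, with $C$ large. By (5.2), $u_0<-1+\delta_0/2$ at $(z_e,y_1+K'w)$. By monotonicity, this holds on the whole vertical ray below that point.

It follows that no high point has $z\ge z_e$, $z\le z_e+Kw$ and $y\le y_1$. For such a point, $V_+$ would have a layer point over $(z_e,y+K'w)$. Then (5.3) would give $u_0\ge-1+\delta_0/2$ there.

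Form an arch from $\Gamma_-$, the segment from $(z_1,y_1)$ to $(z_e,y_1)$, and the vertical ray below $(z_e,y_1)$. Both ends of the arch lie below $t=\frac32T$. By Step 2 and the preceding paragraph, $\Gamma_+$ does not meet the arch.

Consider the horizontal half-lines running to the right from $Q_2$ and $Q_3$. These points are near the edge, and $\rho_-\le\rho_+$. So by Step 2, neither half-line meets $\Gamma_-$.

The half-line from $Q_3$ passes above the ray. The half-line from $Q_2$ crosses the ray exactly once, because $\rho$ increases by at least $c'T/w\gg\sigma_+-\sigma_-$ between $t=5T$ and $t=6T$. Hence the arch separates $Q_2$ from $Q_3$ in $\{t\ge\frac32T\}$. This contradicts the existence of $\Gamma_+$. ∎

*Proof of Proposition 5.1.* After $Y^{8\varepsilon}$ applications of Lemma 5.2, we have $\sigma_+-\sigma_-\le\nu$ and $s\le Y^C\nu$. The total descent is $10Y^{12\varepsilon}\ll Y$. By Corollary 2.2, there is $\sigma(Y)$ such that
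$$|u-R^{\sigma(Y)}|\le Y^{C-N}\qquad\text{for }z\ge0,\ \ Y/8\le y\le Y/2 .$$
Since $\varphi\ge c'$ at the edge, $|\sigma(Y)-\sigma(2Y)|\le C'Y^{C-N}$. So $\sigma(2^j)$ converges. As $N$ is arbitrary, the proposition follows. ∎

## 6. The Classification

*Proof of Theorem 1.1.* Let $R_b$ be the wave of Proposition 4.1. Put $B=\min\{\check R_b^{\sigma_-},R_b^{\sigma_+}\}$.

Near $z=0$, both of these waves differ negligibly from $W_b$. Gluing them with a cutoff in $z$ gives a function $V$ that differs negligibly from $B$. At large heights $V$ is flat and solves the equation up to a negligible error. By Corollary 4.6 and Lemma 3.3, it satisfies $V_y\ge y^{-2}$ on its layer.

For existence, let $u_j$ be the maximal solution below the supersolution $B$ in $\{y<j\}$, with boundary values $B$. It is nondecreasing in $y$. By Corollary 2.2, $u_j\ge V$ up to an error which is negligible uniformly in $j$. By Theorem B, a subsequential limit is a wave, and it differs negligibly from $B$.

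For (ii), let $u$ be a two-layer wave. Proposition 3.5 provides a planar wave, which equals $W_b$ after a translation. We apply Proposition 5.1 to $u$ and to its reflection in $z$. This gives $\sigma_\pm$ such that $u-B$ is negligible. By Lemma 3.9, $u$ is the wave just constructed.

A wave as in (i) is not axially symmetric. Its asymptotic behavior identifies its plane $x=0$ and its planar wave. So Lemma 3.9 also gives the uniqueness in (i). ∎

*Proof of Corollary 1.2.* A two-layer wave determines the plane $x=0$, its planar wave, and the numbers $\sigma_\pm$. The translations preserving $W_b$ add the same number to $\sigma_-$ and $\sigma_+$. The reflection in $z$ sends $u_{b,\sigma_-,\sigma_+}$ to $u_{-b,-\sigma_+,-\sigma_-}$. Together with Theorems A and B, this gives the list and the statement about symmetry planes. The sections of $D_{b,\lambda}$ are bounded because $\rho(y)=o(y)$. ∎

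We have located the edges only within the bounds $c'y/\log y\le\rho(y)=o(y)$. We end with some questions.

**Open Questions.** Is $\rho(y)\sim\pi\mu y/(c\log y)$, as a formal comparison with a grim reaper of width $\mu^{-1}\log y$ suggests? Are the superlevel sets of $D_{b,\lambda}$ convex? For $n\ge4$ the edge can have infinitely many directions. Are two-layer waves then determined by a planar wave together with a measure on the set of these directions?

## References

[AW] D. G. Aronson, H. F. Weinberger, Multidimensional nonlinear diffusion arising in population genetics, *Adv. Math.* 30 (1978).

[BN] H. Berestycki, L. Nirenberg, On the method of moving planes and the sliding method, *Bol. Soc. Brasil. Mat.* 22 (1991).

[BLT] T. Bourni, M. Langford, G. Tinaglia, Collapsing ancient solutions of mean curvature flow, *J. Differential Geom.* 119 (2021).

[CG] J. Chen, C. Gui, Reflection symmetry and uniqueness of Allen–Cahn traveling waves, arXiv:2612.45953.

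[CGHNR] X. Chen, J.-S. Guo, F. Hamel, H. Ninomiya, J.-M. Roquejoffre, Traveling waves with paraboloid like interfaces for balanced bistable dynamics, *Ann. Inst. H. Poincaré Anal. Non Linéaire* 24 (2007).

[dPKW] M. del Pino, M. Kowalczyk, J. Wei, Traveling waves with multiple and nonconvex fronts for a bistable semilinear parabolic equation, *Comm. Pure Appl. Math.* 66 (2013).

[FM] P. C. Fife, J. B. McLeod, The approach of solutions of nonlinear diffusion equations to travelling front solutions, *Arch. Ration. Mech. Anal.* 65 (1977).

[FrM] A. Friedman, B. McLeod, Blow-up of positive solutions of semilinear heat equations, *Indiana Univ. Math. J.* 34 (1985).

[G] C. Gui, Symmetry of traveling wave solutions to the Allen–Cahn equation in $\mathbb R^2$, *Arch. Ration. Mech. Anal.* 203 (2012); arXiv:1102.4020.

[HIMW] D. Hoffman, T. Ilmanen, F. Martín, B. White, Graphical translators for mean curvature flow, *Calc. Var. Partial Differential Equations* 58 (2019).

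[I] T. Ilmanen, Convergence of the Allen–Cahn equation to Brakke's motion by mean curvature, *J. Differential Geom.* 38 (1993).

[MZ] F. Merle, H. Zaag, Optimal estimates for blowup rate and behavior for nonlinear heat equations, *Comm. Pure Appl. Math.* 51 (1998).

[S] O. Savin, Regularity of flat level sets in phase transitions, *Ann. of Math.* 169 (2009).

[SX] J. Spruck, L. Xiao, Complete translating solitons to the mean curvature flow in $\mathbb R^3$ with nonnegative mean curvature, *Amer. J. Math.* 142 (2020).

[T] M. Taniguchi, Axially asymmetric traveling fronts in balanced bistable reaction-diffusion equations, *Ann. Inst. H. Poincaré Anal. Non Linéaire* 36 (2019).

[WW] K. Wang, J. Wei, Finite Morse index implies finite ends, *Comm. Pure Appl. Math.* 72 (2019).
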